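\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amsfonts}
\usepackage{amssymb}

\newcommand\E{{\mathbf{E}}}
\newcommand\F{{\mathbf{F}}}
\newcommand\Ent{{\mathbf{H}}}
\newcommand\Inf{{\mathbf{I}}}
\renewcommand\P{{\mathbf{P}}}
\newcommand\eps{\varepsilon}
\newcommand\dist{\operatorname{dist}}

\theoremstyle{plain}
  \newtheorem{theorem}[subsection]{Theorem}
  \newtheorem{proposition}[subsection]{Proposition}
  \newtheorem{lemma}[subsection]{Lemma}
  \newtheorem{corollary}[subsection]{Corollary}

\theoremstyle{remark}
  \newtheorem{example}[subsection]{Example}

\theoremstyle{definition}
  \newtheorem{definition}[subsection]{Definition}

\begin{document}

\title[Polynomial Bogolyubov and inverse entropy theorems]{Polynomial Bogolyubov and inverse entropy theorems in products of non-abelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
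The polynomial Bogolyubov conjecture predicts that a bounded sum of copies of a set of density $\alpha$ in $\F_2^n$ contains a subgroup of index $\alpha^{-O(1)}$. We prove the corresponding statement for arbitrary direct products of non-abelian finite simple groups of bounded rank, with $54$ factors.

We then combine this with entropy arguments to obtain an inverse theorem, with polynomial bounds, in any direct product of groups of bounded order. A $K$-approximate subgroup $A$ of such a product is covered by $(2K)^{O(1)}$ cosets of a subgroup having a normal series of bounded length, each factor of which is either abelian or entirely covered by $A^{O(1)}$. The same structure holds for random variables of small entropic doubling, with errors linear in the logarithm of the doubling constant. No constant depends on the number of direct factors. The abelian conjecture itself is not settled here.
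\end{abstract}

\maketitle

\section{Introduction}

This paper is about polynomial bounds in inverse theorems for product sets and for Shannon entropy, in groups that are direct products of many finite groups.

\subsection{Polynomial bounds in inverse sumset theory: a quick review}

Let $X_1,X_2$ be independent copies of a random variable $X$ in an abelian group, and suppose that $\Ent(X_1+X_2) \leq \Ent(X)+\log K$. Tao \cite{tao} showed that $X$ differs from the uniform distribution on a coset progression by a random variable of entropy $O_K(1)$. His constants were triple exponential in $K$. Two sharpenings of this kind of statement have since been central to the subject.

The first is the \emph{polynomial Freiman--Ruzsa conjecture}, which asks for errors $O(\log K)$ in entropy, or $K^{O(1)}$ in cardinality. Gowers, Green, Manners and Tao \cite{ggmt,ggmt2} proved it in abelian groups of bounded exponent. In general abelian groups, Raghavan \cite{rag} has obtained the bound $K^{O(\log\log K)}$.

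The second asks that the structure also lie inside a sumset of bounded length. In its basic form this is the \emph{polynomial Bogolyubov conjecture}: for some absolute $k$, and every $A \subset \F_2^n$ of density $\alpha$, the set $kA$ contains a subspace of codimension $O(\log \frac{1}{\alpha})$. Sanders \cite{sanders} obtained codimension $O(\log^4 \frac{2}{\alpha})$ for $k=4$. The exponent was recently lowered to $3$ for $k=4$ \cite{fei,hkl}, and to $2$ for larger $k$ \cite{hkl,prs}. Hosseini, Kelley and Lovett \cite{hkl} also showed that their form of almost-periodicity cannot reach the exponent $1$ for any fixed $k$.

In non-abelian groups, the general structure theorems of Hrushovski \cite{hru} and Breuillard, Green and Tao \cite{bgt} give no explicit bounds. Polynomial bounds are available in linear groups of bounded dimension \cite{helf,bgt-lin,ps}, where a typical conclusion is that the set is soluble modulo a part contained in a bounded power of it. Products of simple groups were treated in \cite{bgs,varju}, with bounded repetition of the factors and with the loss of a small power of the order of the group. Polynomial Bogolyubov theorems are known for $SL_n(\F_q)$ \cite{ekl}, and for alternating groups at densities above $\exp(-n^{1-\eps})$ \cite{kl}.

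The closest non-abelian relative of $\F_2^n$ is the direct power $S^n$ of a fixed simple group, and none of these polynomial bounds applies to it. Its faithful representations have unbounded dimension, while it also has many non-trivial representations of bounded dimension.

\subsection{Notation}

All groups are finite, and logarithms are natural unless a base is shown. We write $\Ent$ for Shannon entropy and $\Inf$ for mutual information. The \emph{density} of $A \subset G$ is $|A|/|G|$, and $A^k$ is the $k$-fold product set. If $G = G_1 \times \dots \times G_n$ and $I \subset \{1,\dots,n\}$, then $G_I := \prod_{j \in I} G_j$ is regarded as a subgroup of $G$, and $\pi_I\colon G \to G_I$ is the projection.

A \emph{$K$-approximate group} is a symmetric set $A$ containing $1$ such that $A^2$ is covered by $K$ left translates of $A$. For a subgroup $P$ we let $[A:P]$ be the number of cosets of $P$ that meet $A$. If $X$ is a random variable, $PX$ denotes the random right coset containing $X$. Some standard facts are collected in Appendix \ref{app}.

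\subsection{Main results}

We begin with dense sets. Let $D(G)$ be the least dimension of a non-trivial complex representation of $G$.

\begin{theorem}[Polynomial Bogolyubov theorem]\label{bog}
Let $G = G_1 \times \dots \times G_n$, and let $A \subset G$ be symmetric of density $\alpha>0$.
\begin{itemize}
\item[(i)] If all the $G_j$ are non-abelian simple groups, then there is a set $I$ with
$$ G_I \subset A^{54} \quad \text{and} \quad \prod_{j \notin I} D(G_j) \leq \alpha^{-108}.$$
In particular, if each $G_j$ is of Lie type and rank at most $r$, or has order at most $r$, then $A^{54}$ contains a normal subgroup of index $\alpha^{-O_r(1)}$.
\item[(ii)] Let the $G_j$ be arbitrary, and suppose that each element of each $[G_j,G_j]$ is a product of $w$ commutators. Then there is a set $I$ with
$$ [G_I,G_I] \subset A^{54w} \quad \text{and} \quad n-|I| \leq 36 \log_2 \frac{1}{\alpha}.$$
\end{itemize}
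\end{theorem}

Thus the polynomial Bogolyubov conjecture holds in the direct powers of every finite perfect group. The example $A = G_I$ shows that the bounds are sharp apart from the constants. The theorem cannot be proved by showing that a product of independent random elements equidistributes on $G_I$:

\begin{example}
Fix a non-abelian simple group $S$ and a small $\beta>0$. Let $X \in S^n$ have independent coordinates, each equal to $1$ with probability $\beta$ and uniform otherwise. Then $\Ent(X) \geq \log |S^n| - O_S(\beta^2 n)$. A product of $k$ independent copies of $X$ has the same form, with $\beta^k$ in place of $\beta$. For fixed $k$ and large $n$, it is therefore far from uniform on every coset of every $S^I$ with $|I| \geq n/2$.
\end{example}

Our main theorem removes the density hypothesis, and allows any factors of bounded order.

\begin{theorem}[Inverse theorem for approximate groups]\label{inv}
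Let $G$ be a subgroup of a direct product of groups of order at most $b$, and let $A \subset G$ be a $K$-approximate group. Then there are a subgroup $\Gamma \leq G$ and normal subgroups
$$ \{1\} = \Gamma_0 \leq \Gamma_1 \leq \dots \leq \Gamma_\ell = \Gamma$$
of $\Gamma$, with $\ell \leq 2b$, such that the following hold.
\begin{itemize}
\item[(i)] $[A:\Gamma] \leq (2K)^{O_b(1)}$.
\item[(ii)] Each factor $\Gamma_i/\Gamma_{i-1}$ is either abelian or a direct product of non-abelian simple groups. In the second case $\Gamma_i \subset A^{k} \Gamma_{i-1}$, where $k = O_b(1)$.
\end{itemize}
\end{theorem}

In the simplest case this takes the form familiar from linear groups.

\begin{corollary}\label{minimal}
Let $S$ be a non-abelian simple group whose proper subgroups are soluble, such as $A_5$. Then every $K$-approximate group $A \subset S^n$ is covered by $(2K)^{O_S(1)}$ cosets of a subgroup $\Gamma$, which has a normal subgroup $N \subset A^{O_S(1)}$ with $\Gamma/N$ soluble.
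\end{corollary}

Finally, we have a version for Shannon entropy, with errors linear in the logarithm of the doubling constant.

\begin{theorem}[Inverse entropy theorem]\label{ent}
Let $G$ be as in Theorem \ref{inv}, let $X,X'$ be independent copies of a $G$-valued random variable, and put $d := 1+\Ent(X^{-1}X')-\Ent(X)$. Then there are a subgroup $\Gamma$ and a normal series $\Gamma_0 \leq \dots \leq \Gamma_\ell$ of $\Gamma$, with $\ell \leq 2b$, such that $\Ent(\Gamma X) = O_b(d)$. Each factor is either abelian or a direct product of non-abelian simple groups, and in the second case
$$ \Ent(\Gamma_{i-1} X \,|\, \Gamma_i X) \geq \log |\Gamma_i/\Gamma_{i-1}| - O_b(d).$$
\end{theorem}

We stress what is not proved. Theorems \ref{inv} and \ref{ent} say nothing about how the abelian factors are filled, so they are empty for soluble $G$. To cover those factors by $A^{k}$ as well would require the polynomial Bogolyubov conjecture in $\F_2^n$. We do not settle that conjecture, nor the polynomial Freiman--Ruzsa conjecture in the integers.

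\subsection{The method}

Theorem \ref{bog} is proved in Section \ref{bog-sec}. We first show that $A^9$ projects \emph{onto} all but a few coordinates; see \cite{dm} for a Sauer--Shelah theorem for sumsets in a related spirit. The proof balances losses in some factors against gains in others, an idea taken from Frankl and R\"odl \cite{fr}. A commutator then removes the uncontrolled coordinates.

Section \ref{high-sec} contains two entropy tools that are valid in every group. One uses the entropy increment from Gilmer's work on union-closed families \cite{gilmer}, and the other uses a penalised minimiser in the manner of \cite{ggmt}. In Section \ref{layer-sec} we combine them with Theorem \ref{bog} and the homomorphism test of \cite{blr} to treat one semisimple layer. (Approximate homomorphisms play a similar part in \cite{varju}.) The inverse theorems follow in Section \ref{inv-sec}.

\section{Projections and commutators}\label{bog-sec}

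Call $\theta \in (0,1/2]$ \emph{admissible} for a group $G$ if $F_1F_2F_3 = G$ whenever $F_1,F_2,F_3 \subset G$ all have density greater than $\theta$. The value $1/2$ is always admissible, by the pigeonhole principle.

\begin{proposition}[Projection estimate]\label{proj}
Let $G = G_1 \times \dots \times G_n$, and let $\theta_j$ be admissible for $G_j$. Let $A_1,\dots,A_9 \subset G$ have positive densities $\alpha_1,\dots,\alpha_9$. Then there is a set $I$ with
$$ \pi_I(A_1 \cdots A_9) = G_I \quad\text{and}\quad \prod_{j \notin I} \theta_j^{1/2} \geq \alpha_1 \cdots \alpha_9.$$
\end{proposition}

\begin{proof}
We induct on $n$, the case $n=0$ being trivial. Write $G = G_1 \times G'$ and $\theta := \theta_1$. Let $B_i$ be the projection of $A_i$ to $G'$, and write its density as $t_i \alpha_i$, so that $t_i \geq 1$.

Suppose first that some $t_i \geq \theta^{-1/2}$. The product of the densities of the $B_i$ is then at least $\theta^{-1/2} \alpha_1 \cdots \alpha_9$. We apply the induction hypothesis to the $B_i$, and leave the index $1$ out of $I$.

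Now suppose that every $t_i < \theta^{-1/2}$. Choose the three indices $i$ with the smallest $t_i$. For each of these, let $B'_i$ be the set of points of $B_i$ above which the fibre of $A_i$ has density greater than $\theta$ in $G_1$. Its density $\beta_i$ obeys $\alpha_i \leq \beta_i + \theta(t_i\alpha_i - \beta_i)$, and hence
$$ \beta_i \geq \frac{1-\theta t_i}{1-\theta}\, \alpha_i \geq t_i^{-2} \alpha_i.$$
For the last step, note that $t^2(1-\theta t)$ is log-concave on $[1,\theta^{-1/2}]$. It is at least $1-\theta$ at both endpoints, because $1/\theta \geq 1+\theta^{1/2}$.

For the other six indices put $B'_i := B_i$. The gains $t_i$ at these six indices make up for the three losses $t_i^{-2}$, so the product of the densities of the $B'_i$ is at least $\alpha_1 \cdots \alpha_9$. Let $I'$ be given by the induction hypothesis for the $B'_i$. Given $y \in G_{I'}$, choose $b_i \in B'_i$ with $\pi_{I'}(b_1 \cdots b_9) = y$. The nine fibres above the $b_i$ are non-empty, and three of them have density greater than $\theta$. Their product is therefore $G_1$, and we may take $I := I' \cup \{1\}$.
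\end{proof}

\begin{proposition}[Commutators]\label{comm}
Let $G$ and $\theta_j$ be as above, and let $A \subset G$ be symmetric of density $\alpha>0$. Then there is a set $I$ with $\prod_{j \notin I} \theta_j \geq \alpha^{36}$ such that $[u,v] \in A^{54}$ for all $u,v \in G_I$.
\end{proposition}

\begin{proof}
Proposition \ref{proj} gives a set $J$ with $\pi_J(A^9) = G_J$ and $\prod_{j \notin J} \theta_j \geq \alpha^{18}$. Some coset of $G_J$ meets $A$ in at least $\alpha|G_J|$ points, so $A' := A^2 \cap G_J$ has density at least $\alpha$ in $G_J$. A second application of Proposition \ref{proj}, inside $G_J$, gives $I \subset J$ with $\pi_I((A')^9) = G_I$ and $\prod_{j \in J \backslash I} \theta_j \geq \alpha^{18}$.

Let $u,v \in G_I$. Choose $\tilde u \in A^9$ with $\pi_J(\tilde u) = u$, and $\tilde v \in (A')^9 \subset A^{18}$ with $\pi_I(\tilde v) = v$. Then $\tilde u$ is trivial on $J \backslash I$, and $\tilde v$ is trivial outside $J$. Thus $[u,v] = [\tilde u,\tilde v] \in A^{54}$.
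\end{proof}

Theorem \ref{bog}(ii) is Proposition \ref{comm} with every $\theta_j = 1/2$. For (i) we use the theorem of Gowers \cite{gowers}, in the form given in \cite{np}: three subsets of a group $G$ have product $G$ if the product of their densities exceeds $1/D(G)$. We may therefore take $\theta_j := \min(1/2, D(G_j)^{-1/3})$. Every element of a non-abelian simple group is a commutator \cite{lost}, so $G_I \subset A^{54}$. The final assertion follows from the bound $|G_j| \leq D(G_j)^{O_r(1)}$ of Landazuri and Seitz \cite{ls}. This proves Theorem \ref{bog}.

\section{Subgroups of high probability}\label{high-sec}

Let $h(q)$ denote the entropy of a boolean variable of mean $q$. Both results of this section rest on the following estimate.

\begin{lemma}\label{rare}
There is an absolute constant $\delta \in (0,1/4]$ with the following property. Let $s,s'$ be independent boolean variables with means $q,q'$. Let $\zeta$ be a boolean variable that equals $s+s'$ whenever $ss'=0$. Then
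$$ \Inf(s,s';\zeta) \geq (1-q')h(q),$$
and if $q,q' \leq \delta$ then
$$ \Inf(s,s';\zeta) \geq \tfrac{3}{4}\big(h(q)+h(q')\big).$$
\end{lemma}

\begin{proof}
We have $\Inf(s,s';\zeta) \geq \Inf(s;\zeta|s')$, and $\zeta = s$ when $s'=0$. This gives the first bound. For the second, the pair $(\zeta,ss')$ determines $(s,s')$ unless exactly one of $s,s'$ equals $1$. Hence
$$ \Ent(s,s'|\zeta) \leq h(qq') + (q+q')\log 2 \leq h(q^2)+h((q')^2) + (q+q')\log 2.$$
Since $h(q^2)+q \log 2 = o(h(q))$ as $q \to 0$, the claim follows.
\end{proof}

From now on we fix the absolute constant $\eps := \delta/6$. Our first tool allows any number of highly probable subgroups to be intersected, at a cost that does not depend on their number.

\begin{proposition}[Intersection estimate]\label{inter}
Let $U,U'$ be independent copies of a random variable in a group $G$. Let $P_1,\dots,P_m$ be subgroups with $\P(U \in P_j) \geq 1-\eps$ for each $j$, and put $P := \bigcap_j P_j$. Then
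$$ \Ent(PU) \leq 6\big(\Ent(U^{-1}U') - \Ent(U)\big).$$
\end{proposition}

\begin{proof}
Write $Z := U^{-1}U'$ and $d := \Ent(Z)-\Ent(U) = \Inf(U';Z)$. Let $s_j, s'_j, \zeta_j$ be the indicators of the events $U \notin P_j$, $U' \notin P_j$, $Z \notin P_j$. Let $s := (s_j)_j$ and $s' := (s'_j)_j$. We first bound $\Ent(s)$.

Since $\Ent(Z|s,s') \geq \Ent(U|s) = \Ent(U)-\Ent(s)$, we have
\begin{equation}\label{upper}
\Inf(s,s';Z) \leq d + \Ent(s).
\end{equation}
In the other direction, the chain rule gives
$$ \Inf(s,s';Z) \geq \sum_j \Inf(s_j,s'_j;\zeta_j \,|\, s_{<j},s'_{<j}).$$
Fix $j$, and put $q := \P(s_j=1|s_{<j})$ and $q' := \P(s'_j=1|s'_{<j})$. These are independent and identically distributed with mean at most $\eps$, so $\P(q' \leq \delta) \geq 5/6$. We apply the second part of Lemma \ref{rare} when $q,q' \leq \delta$, and the first part when exactly one of $q,q'$ exceeds $\delta$. The $j^{\operatorname{th}}$ summand is then at least
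$$ \P(q' \leq \delta) \Big( \tfrac{3}{2}\, \E\, h(q) 1_{q \leq \delta} + 2(1-\delta)\, \E\, h(q) 1_{q>\delta} \Big) \geq \tfrac{5}{4}\, \E\, h(q) = \tfrac54\, \Ent(s_j|s_{<j}).$$
Summing over $j$ and comparing with \eqref{upper}, we obtain $\Ent(s) \leq 4d$.

If $s_j=0$ then $P_jZ = P_jU'$. The set $\{j: s_j=0\}$ is independent of $U'$, and contains each $j$ with probability at least $1-\eps$. The cosets $P_jU'$ together determine $PU'$. By Shearer's inequality \cite{cgfs} we conclude that
$$ (1-\eps) \Ent(PU') \leq \Inf(U';Z|s) \leq \Inf(U';Z) + \Ent(s) \leq 5d,$$
and the claim follows.
\end{proof}

The second tool locates a subgroup in which the approximate group equidistributes in all small quotients.

\begin{definition}
A random variable $X$ in $\Gamma$ is \emph{$c$-regular} in $\Gamma$ if $\P(\rho(X)=y) \geq \frac{1}{2|P|}$ for every surjective homomorphism $\rho\colon \Gamma \to P$ with $|P| \leq c$, and every $y \in P$.
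\end{definition}

\begin{proposition}[Regularisation]\label{reg}
Let $A \subset G$ be a $K$-approximate group, and let $c \geq 2$. Then there are a subgroup $\Gamma \leq G$ and a random variable $X$ in $A^2 \cap \Gamma$ which is $c$-regular in $\Gamma$ and obeys
$$ \Ent(X) \geq \log |A| - O_c(\log K).$$
\end{proposition}

\begin{proof}
Let $0<\eta<1/4$ be sufficiently small depending on $c$. By compactness, we can choose independent $A$-valued random variables $X,Y$ minimising
$$ \Ent(X^{-1}Y) - (\tfrac12+\eta)\big(\Ent(X)+\Ent(Y)\big).$$
This quantity is at least $-\eta(\Ent(X)+\Ent(Y))$. For uniform $X,Y$ it is at most $\log K - 2\eta \log|A|$. Hence the minimiser obeys $\Ent(X) \geq \log|A| - \eta^{-1}\log K$.

Let $s$ be a function of $X$, and $s'$ a function of $Y$. Conditioning on the values of $s$ and $s'$ produces further competitors. On averaging over these values, we obtain
\begin{equation}\label{min}
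\Inf(s,s';X^{-1}Y) \leq (\tfrac12+\eta)\big(\Ent(s)+\Ent(s')\big).
\end{equation}
Multiply $X$ and $Y$ on the right by elements of $A$, so that both ranges contain $1$ and lie in $A^2$. This preserves \eqref{min}. Let $\Gamma$ be the group generated by the two ranges.

Let $\rho\colon \Gamma \to P$ be surjective with $|P| \leq c$. Taking $s = \rho(X)$ and $s'=\rho(Y)$ in \eqref{min} shows that $\dist(\rho(X),\rho(Y)) \leq 2\eta \log c$, with $\dist$ as in \eqref{dist-def}. By Lemma \ref{zero} and compactness, $\rho(X)$ and $\rho(Y)$ are close to uniform on two cosets $P_0u$ and $P_0v$ of one subgroup $P_0 \leq P$. The error is as small as we please if $\eta$ is small enough.

Now let $s,s',\zeta$ be the indicators of the events
$$ \rho(X) \notin P_0u, \qquad \rho(Y) \notin P_0v, \qquad u\rho(X^{-1}Y)v^{-1} \notin P_0.$$
The means of $s$ and $s'$ are at most $\delta$. Since $\frac34 > \frac12+\eta$, Lemma \ref{rare} and \eqref{min} force both means to vanish. The ranges of $X$ and $Y$ contain $1$ and generate $\Gamma$, so $P_0 = P$. Thus $\rho(X)$ is close to uniform on $P$, as required.
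\end{proof}

\section{The semisimple layer}\label{layer-sec}

Throughout this section, $b \geq 2$ and $\Gamma$ is a subgroup of a direct product of groups of order at most $b$. Implied constants may depend on $b$, and $\gg 1$ means bounded below by a positive constant.

Let $L$ be the intersection of the kernels of all homomorphisms from $\Gamma$ to groups of order less than $b$, and put $M := [L,L]$. The projection of $L$ to any coordinate lies in every non-trivial normal subgroup of the projection of $\Gamma$. It is therefore trivial or minimal normal. It follows that $M$ is a subdirect product, and hence a direct product, of non-abelian simple groups. Thus
$$ M = R_1 \times \dots \times R_m,$$
where the $R_j$ are minimal normal subgroups of $\Gamma$.

Let $C_j$ be the centraliser of $R_j$ in $\Gamma$, and let $\rho_j\colon \Gamma \to P_j := \Gamma/C_j$ be the quotient map. We identify $R_j$ with its image, a minimal normal subgroup of $P_j$. Lemma \ref{chief} gives $|P_j| \leq b$. As $\rho_j$ is non-trivial on $L$, in fact $|P_j| = b$. For $x \in M$ we write $x_j = \rho_j(x)$ for the component in $R_j$. We also write $R_I := \prod_{j \in I} R_j$ and $N_I := \prod_{j \notin I} R_j$. Finally, set $c := \lceil b^{1+\log_2 b} \rceil$.

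\begin{proposition}[One layer]\label{layer}
Let $d \geq 1$, and let $B \subset \Gamma$ be an $e^d$-approximate group. Suppose that there is a $B$-valued random variable $X$ which is $c$-regular in $\Gamma$ and obeys $\Ent(X) \geq \log|B|-d$. Then there is a set $I$ such that $\Gamma' := \bigcap_{j \notin I} C_j$ obeys
$$ [B:\Gamma'] \leq e^{O(d)} \quad\text{and}\quad \Gamma' \cap M = R_I \subset B^{O(1)}.$$
\end{proposition}

We need two lemmas. The first says that a single coordinate, if it carries some entropy, is either nearly uniform or contributes to the doubling. For a probability distribution $p$ on a group, write $\check p(x) := p(x^{-1})$.

\begin{lemma}\label{local}
Let $R$ be a minimal normal subgroup of a group $P$ of order at most $b$. Let $p$ be a random probability distribution on $P$, always supported on some coset of $R$, and let $p'$ be an independent copy of $p$. Suppose that $\E\, p(y) \geq \frac{1}{2|P|}$ for all $y \in P$, and that $\E\, \Ent(p) \geq \eps$. Then
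$$ \log|R| - \E\, \Ent(p) = O(\Delta), \quad\text{where}\quad \Delta := \E\big( \Ent(\check p * p') + \Ent(p * \check p') - 2\Ent(p)\big).$$
\end{lemma}

\begin{proof}
Consider first the case $\Delta=0$. By Lemma \ref{zero}, applied to $p,p'$ and to their reflections, there are fixed subgroups $Q,Q' \leq R$ such that $p$ is almost surely uniform on a set of the form $Qy = yQ'$. Every $y \in P$ lies in such a set, so $y^{-1}Qy = Q'$ for all $y$. Hence $Q$ is normal in $P$. It is non-trivial because $\E\,\Ent(p) \geq \eps$, and so $Q=R$.

The laws of $p$ satisfying the hypotheses form a compact set. So if $\Delta$ is sufficiently small, then with probability at least $1/2$ we have $p' \geq \frac{1}{2|R|}$ throughout a coset of $R$. On this event, the concavity of entropy gives $\Ent(\check p * p') \geq \frac12 \log|R| + \frac12 \Ent(p)$. Both convolutions always have entropy at least $\Ent(p)$. Therefore $\Delta \geq \frac14(\log|R| - \E\,\Ent(p))$. If $\Delta$ is not small, the claim is trivial.
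\end{proof}

The second lemma produces a supply of elements of $M$.

\begin{lemma}\label{word}
Under the hypotheses of Proposition \ref{layer}, there is a random variable $W$ in $B^{O(1)} \cap M$ such that
$$ \P(W_j = r_j \text{ for all } j \in F) \gg 1$$
for every set $F$ of at most $1+\log_2 b$ indices and all $r_j \in R_j$.
\end{lemma}

\begin{proof}
Let $\Phi$ be the free group on $c$ generators. Let $\Lambda$ be the intersection of the kernels of all homomorphisms from $\Phi$ to groups of order less than $b$. Any homomorphism $\Phi \to \Gamma$ sends $\Lambda$ into $L$, and hence $[\Lambda,\Lambda]$ into $M$. Choose a finite set of words $\mathcal{W} \subset [\Lambda,\Lambda]$ that has the same image as $[\Lambda,\Lambda]$ under every homomorphism from $\Phi$ to a group of order at most $c$. This set depends only on $b$. Let $W$ be a uniformly random word from $\mathcal{W}$, evaluated at $c$ independent copies of $X$.

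The quotient $\Gamma_F := \Gamma/\bigcap_{j \in F} C_j$ has order at most $c$ and contains $R_F$. Fix a surjection $\psi\colon \Phi \to \Gamma_F$. Suppose that $R_j \not\subset \psi(\Lambda)$ for some $j \in F$. Then $R_j \cap \psi(\Lambda)$ is trivial, so $R_j$ becomes a chief factor of a quotient of $\Phi/\Lambda$, with centraliser of index $b$. This contradicts Lemma \ref{chief}, because $\Phi/\Lambda$ embeds in a finite product of groups of order less than $b$.

Thus $R_F \subset \psi(\Lambda)$. Since $R_F$ is perfect, $R_F \subset \psi(\mathcal{W})$. By regularity, the copies of $X$ map to the images under $\psi$ of the free generators with probability at least $(2c)^{-c}$. The claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{layer}]
We first find a set of coordinates on which $B$ is dense, and show that they almost determine the other coordinates. We then show that the other coordinates can be centralised at small cost.

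\emph{Step 1: a dense set of coordinates.} For any $J$, the coset $N_JX$ carries the same information as $MX$ together with the $\rho_j(X)$ for $j \in J$. Start with $J = \emptyset$, and keep adding an index $j$ with $\Ent(\rho_j(X)|N_JX) \geq \eps$ for as long as there is one. When this stops,
\begin{equation}\label{stop}
\Ent(\rho_j(X) \,|\, N_JX) < \eps \quad \text{for all } j.
\end{equation}

Let $T$ be the image of $X$ in $\Gamma/N_J$, and let $T'$ be an independent copy. By Lemma \ref{approx}(iv), $\Ent(T) \geq \log[B:N_J] - O(d)$. The image of $B$ is an $e^d$-approximate group, so
$$ \Ent(T^{-1}T') + \Ent(T(T')^{-1}) - 2\Ent(T) = O(d).$$
For $j \in J$, let $p_j$ be the conditional distribution of $\rho_j(X)$ given $MX$ and the coordinates chosen before $j$. It obeys the hypotheses of Lemma \ref{local}; let $\Delta_j$ be the corresponding quantity.

Expand the three entropies above by the chain rule, starting with the image in $\Gamma/M$ and continuing in the chosen order. In the terms for $j$, condition on all earlier coordinates of both $T$ and $T'$, which can only decrease the first two entropies. The contribution of $\Gamma/M$ is non-negative, so $\sum_{j \in J} \Delta_j = O(d)$. Lemma \ref{local} now gives
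$$ \Ent(N_JX \,|\, MX) = \sum_{j \in J} \E\,\Ent(p_j) \geq \log|R_J| - O(d).$$
Thus $B$ meets at least $e^{-O(d)}|R_J|$ cosets of $N_J$ within a single coset of $M$. It follows that $\pi_J(B^2 \cap M)$ has density at least $e^{-O(d)}$ in $R_J$.

By Proposition \ref{proj}, there is $J' \subset J$ with $|J \backslash J'| = O(d)$ and $\pi_{J'}(B^{18} \cap M) = R_{J'}$. Write $\pi := \pi_{J'}$, and fix a map
$$ f\colon R_{J'} \to B^{18} \cap M \quad\text{with}\quad \pi(f(y)) = y.$$

\emph{Step 2: the kernel is small.} Let $X,\tilde X$ be conditionally independent trials relative to $N_JX$, and put $U := \tilde X^{-1}X \in B^2 \cap N_J$. By Lemma \ref{approx}(i),
$$ \Ent(U) \geq \Ent(X|N_JX) \geq \log|B| - d - \log[B:N_J] \geq \log|B^4 \cap N_J| - O(d).$$
Two independent samples of a distribution differ with probability at most its entropy. So \eqref{stop} gives $\P(U_j=1) \geq 1-\eps$ for all $j$. Apply Proposition \ref{inter} to the subgroups $\{x \in M: x_j=1\}$, whose intersection is trivial. Since $U^{-1}U'$ lies in $B^4 \cap N_J$, we obtain $\Ent(U) = O(d)$. Hence $|B^4 \cap N_J| \leq e^{O(d)}$.

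As $N_J$ has index $e^{O(d)}$ in $N_{J'}$, Lemma \ref{approx}(i) now yields
\begin{equation}\label{small}
|B^t \cap N_{J'}| \leq e^{O_t(d)} \quad\text{for each } t \geq 1.
\end{equation}

\emph{Step 3: the kernel involves every remaining coordinate.} Let $y,z$ be uniform in $R_{J'}$, and let $W$ be as in Lemma \ref{word}, all three independent. Put
$$ V' := f(y)f(z)f(yz)^{-1}, \qquad V'' := f(\pi(W)y) f(y)^{-1} W^{-1}.$$
Both lie in $B^{O(1)} \cap N_{J'}$. Let $V$ be one of the two, chosen by a fair coin. We claim that
\begin{equation}\label{noise}
\P(V_j \neq 1) \gg 1 \quad\text{for every } j \notin J'.
\end{equation}
This is clear if $\P(V'_j \neq 1) > 1/8$. Otherwise, Lemma \ref{test} gives a homomorphism $\phi\colon R_{J'} \to R_j$ with $\P(f(y)_j \neq \phi(y)) \leq 1/4$. The kernel of $\phi$ is a normal subgroup of index at most $b$ in a product of non-abelian simple groups. So $\phi$ depends only on a set $F \subset J'$ of at most $\log_2 b$ coordinates.

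By Lemma \ref{word}, with probability $\gg 1$ the element $W$ is trivial on $F$ and has $W_j \neq 1$. Condition on such a $W$. With probability at least $1/2$ we then have
$$ f(\pi(W)y)_j = \phi(\pi(W)y) = \phi(y) = f(y)_j,$$
in which case $V''_j = W_j^{-1} \neq 1$. This proves \eqref{noise}.

\emph{Step 4: centralising the remaining coordinates.} Let $V^*$ be the conjugate of $V$ by an independent copy of $X$. Fix $j \notin J'$ and $g \in P_j \backslash \{1\}$. The conjugates of any non-trivial element of $R_j$ generate $R_j$, and $g$ does not centralise $R_j$. By \eqref{noise} and regularity, $g$ therefore fails to commute with $V^*_j$ with probability $\gg 1$.

Let $\mathbf{V}$ be a tuple of $t$ independent copies of $V^*$, independent of $X$. By the union bound, we can choose $t=O(1)$ so that the following holds for each $j \notin J'$. With probability at least $1-\eps$, every element of $\Gamma$ that centralises $\mathbf{V}$ lies in $C_j$.

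The conjugated tuple $X^{-1}\mathbf{V}X$ takes values in $(B^{O(1)} \cap N_{J'})^t$, so it has entropy $O(d)$ by \eqref{small}. Let $X,\tilde X$ now be conditionally independent trials relative to $(\mathbf{V}, X^{-1}\mathbf{V}X)$, and put $U := \tilde X X^{-1} \in B^2$. Then $U$ centralises $\mathbf{V}$, so $\P(U \in C_j) \geq 1-\eps$ for each $j \notin J'$. Also
$$ \Ent(U) \geq \Ent(X \,|\, \mathbf{V}, X^{-1}\mathbf{V}X) \geq \Ent(X) - O(d) \geq \log|B^4| - O(d).$$
Put $C := \bigcap_{j \notin J'} C_j$. Proposition \ref{inter} gives $\Ent(CU) = O(d)$. By Lemma \ref{approx}(iv), we conclude that $[B:C] \leq e^{O(d)}$.

\emph{Step 5: exact containment.} We have $C \cap M = R_{J'}$. By Lemma \ref{approx}(i), (iii) and Step 1,
$$ |B^2 \cap R_{J'}| \geq \frac{|B|}{[B:C][B:M]} \geq e^{-O(d)} |B^{18} \cap M| \geq e^{-O(d)}|R_{J'}|.$$
Apply Theorem \ref{bog}(ii) to $B^2 \cap R_{J'}$. The $R_j$ are perfect and of bounded order, so we obtain $I \subset J'$ with $|J' \backslash I| = O(d)$ and $R_I \subset B^{O(1)}$. The group $\Gamma' = \bigcap_{j \notin I} C_j$ has index at most $b^{O(d)}$ in $C$, and $\Gamma' \cap M = R_I$. The proposition follows.
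\end{proof}

\section{Proof of the inverse theorems}\label{inv-sec}

We prove Theorem \ref{inv} by induction on $b$, the case $b=1$ being trivial. Write $d := 1+\log K$, and let implied constants depend on $b$.

Apply Proposition \ref{reg}, with $c$ as in Section \ref{layer-sec}, to obtain a subgroup $\Gamma^*$ and a random variable $X$. The set $B := A^2 \cap \Gamma^*$ is a $K^3$-approximate group. It has at least $e^{\Ent(X)}$ elements, so $[A:\Gamma^*] \leq e^{O(d)}$ by Lemma \ref{approx}(i). Also $\Ent(X) \geq \log|B| - O(d)$.

Form $L$ and $M$ for the group $\Gamma^*$, and apply Proposition \ref{layer}. Using Lemma \ref{approx}(iii), we obtain a subgroup $\Gamma'$ with $[A:\Gamma'] \leq e^{O(d)}$. Its normal subgroups
$$ \Gamma_1 := \Gamma' \cap M \quad\text{and}\quad \Gamma_2 := \Gamma' \cap L$$
have the following properties. The group $\Gamma_1$ is a product of non-abelian simple groups and lies in $A^{O(1)}$. The quotient $\Gamma_2/\Gamma_1$ is abelian. The quotient $\Gamma'/\Gamma_2$ embeds in a direct product of groups of order at most $b-1$.

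Apply the induction hypothesis to the image of $A^2 \cap \Gamma'$ in $\Gamma'/\Gamma_2$, which is a $K^3$-approximate group. Pull the resulting subgroup and series back to $\Gamma'$. This gives $\Gamma$ and $\Gamma_3,\dots,\Gamma_\ell$ obeying (ii), and (i) follows from Lemma \ref{approx}(iii). Theorem \ref{inv} is proved.

Corollary \ref{minimal} follows from the first stage of this argument, with $b=|S|$, $\Gamma := \Gamma'$ and $N := \Gamma_1$. Indeed, the only possible non-abelian composition factor of a subgroup of $S^n$ is $S$ itself. The group $\Gamma'/\Gamma_1$ has no such factor, so it is soluble.

It remains to prove Theorem \ref{ent}. We pass from entropy to sets by an argument modelled on the abelian one of Green, Manners and Tao \cite{gmt}. We use the Ruzsa triangle inequality
\begin{equation}\label{tri}
\Ent(UW) \leq \Ent(UV^{-1}) + \Ent(VW) - \Ent(V)
\end{equation}
for independent $U,V,W$. Its proof in \cite{tao} does not use commutativity.

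Let $Z := X^{-1}X'$, and let $\kappa(x)$ be the relative entropy of $x^{-1}X'$ with respect to $Z$. Then $\E\,\kappa(X) = \Ent(Z)-\Ent(X) \leq d$. So the set $B$ of those $x$ in the range of $X$ with $\kappa(x) \leq 2d$ has probability $\lambda \geq 1/2$. For any $B$-valued $U$ independent of $X$, Gibbs' inequality gives
\begin{equation}\label{gibbs}
\Ent(U^{-1}X) \leq \E \log \frac{1}{p_Z(U^{-1}X)} = \Ent(X) + \E\,\kappa(U) \leq \Ent(X)+2d,
\end{equation}
where $p_Z$ is the distribution of $Z$. In particular $\log|B| \leq \Ent(X)+2d$.

For a lower bound on $|B|$, let $e_1,e_0$ be the entropies of $X$ conditioned to $B$ and to its complement. (If $\lambda=1$, put $e_0 := e_1$.) Their weighted mean $\bar e := \lambda e_1 + (1-\lambda) e_0$ is at least $\Ent(X)-\log 2$. Conditioning $Z$ on whether each of $X,X'$ lies in $B$ gives
$$ \Ent(Z) \geq \bar e + \lambda(1-\lambda)|e_1-e_0|.$$
Hence $(1-\lambda)|e_1-e_0| \leq 2d$, and so $\log|B| \geq e_1 \geq \Ent(X)-3d$.

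If $U,U'$ are independent and uniform on $B$, then \eqref{tri} and \eqref{gibbs} give $\Ent(U^{-1}U') \leq \log|B|+7d$. So the equation $u_1^{-1}u_2 = u_3^{-1}u_4$ has at least $e^{-7d}|B|^3$ solutions in $B$. By the non-commutative Balog--Szemer\'edi--Gowers theorem \cite[Theorem 5.4]{tao-prod}, there are an $e^{O(d)}$-approximate group $A$ and an element $g$ with
$$ |A| \leq e^{O(d)}|B| \quad\text{and}\quad |B \cap Ag| \geq e^{-O(d)}|B|.$$

Now let $U$ be uniform on $B \cap Ag$. Let $N$ be any subgroup, and let $U_N$ be uniform on $N$, with $U,U_N,X$ independent. Two applications of \eqref{tri} and \eqref{gibbs} show that $\Ent(U_NX) = \Ent(U_NU)+O(d)$. Subtracting $\log|N|$ and applying Lemma \ref{approx}(iv) to $Ug^{-1}$, we obtain
\begin{equation}\label{dict}
\Ent(NX) = \log[A:N] + O(d).
\end{equation}

Apply Theorem \ref{inv} to $A$. Then \eqref{dict} gives $\Ent(\Gamma X) = O(d)$. For a non-abelian factor we have
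$$ |A\Gamma_i| \leq |A^{k+1}\Gamma_{i-1}| \leq e^{O(d)}|A\Gamma_{i-1}|.$$
Since $|AN| = [A:N]\,|N|$, we conclude from \eqref{dict} that
$$ \Ent(\Gamma_{i-1}X) - \Ent(\Gamma_iX) \geq \log|\Gamma_i/\Gamma_{i-1}| - O(d).$$
The left-hand side is $\Ent(\Gamma_{i-1}X|\Gamma_iX)$. This completes the proof of Theorem \ref{ent}.

\appendix

\section{Basic properties of groups and entropy}\label{app}

Homomorphic images of $K$-approximate groups are again $K$-approximate groups. Since an approximate group $A$ is symmetric, $[A:P]$ is the same for left and right cosets.

\begin{lemma}\label{approx}
Let $A$ be a $K$-approximate group, let $P,P'$ be subgroups, and let $t \geq 1$.
\begin{itemize}
\item[(i)] $|A^2 \cap P| \geq |A|/[A:P]$, and $|A^t \cap P| \leq K^t |A|/[A:P]$.
\item[(ii)] $A^2 \cap P$ is a $K^3$-approximate group.
\item[(iii)] $[A:P \cap P'] \leq [A:P][A:P']$. If $P' \leq P$, then $[A:P'] \leq [A:P][A^2 \cap P:P']$.
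\item[(iv)] If $U$ takes values in $A^t$, then $\Ent(PU) \geq \log[A:P] + \Ent(U) - \log|A| - 2t \log K$.
\end{itemize}
\end{lemma}

\begin{proof}
The part of a left translate of $A$ lying in one left coset of $P$ is contained in a left translate of $A^2 \cap P$. This gives the first bound in (i), part (ii), and the second bound in (iii). The first bound in (iii) is clear.

The set $A^{t+1}$ has at most $K^t|A|$ elements and contains $[A:P]$ disjoint translates of $A^t \cap P$. This completes (i). Finally, $\Ent(U|PU) \leq \log|A^{2t} \cap P|$, so (iv) follows from (i).
\end{proof}

For independent $X,Y$ we define the Ruzsa distance
\begin{equation}\label{dist-def}
\dist(X,Y) := \Ent(X^{-1}Y) - \tfrac12\Ent(X) - \tfrac12\Ent(Y).
\end{equation}
It is non-negative, because $\Ent(X^{-1}Y) \geq \max(\Ent(X),\Ent(Y))$.

\begin{lemma}\label{zero}
If $\dist(X,Y)=0$, then $X$ and $Y$ are uniform on right cosets of the same subgroup.
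\end{lemma}

\begin{proof}
We have $\Ent(X^{-1}Y) = \Ent(Y)$, so $X^{-1}Y$ is independent of $X$. The distribution of $Y$ is therefore left-invariant under the group $Q$ generated by the elements $x(x')^{-1}$, with $x,x'$ in the range of $X$. Likewise, $X$ is left-invariant under the group $Q'$ formed in the same way from $Y$. These invariances force $Q=Q'$, and each range lies in a single right coset of this group.
\end{proof}

The next lemma is the homomorphism test of Blum, Luby and Rubinfeld \cite{blr}.

\begin{lemma}\label{test}
Let $f\colon Q \to R$ be a map between groups, and suppose that $f(y)f(z) \neq f(yz)$ with probability $\xi \leq 1/8$ for independent uniform $y,z$. Then there is a homomorphism $\phi$ with $\P(f(y) \neq \phi(y)) \leq 2\xi$.
\end{lemma}

\begin{proof}
Fix $y$, and let $z,z'$ be independent and uniform. With probability at least $1-2\xi$ we have both $f(yz') = f(yz)f(z^{-1}z')$ and $f(z') = f(z)f(z^{-1}z')$. In that case $f(yz)f(z)^{-1} = f(yz')f(z')^{-1}$. So $f(yz)f(z)^{-1}$ takes one value $\phi(y)$ with probability at least $1-2\xi$.

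Given $y,y'$, since $6\xi<1$ there is a $z$ with
$$ \phi(y') = f(y'z)f(z)^{-1}, \quad \phi(y) = f(yy'z)f(y'z)^{-1}, \quad \phi(yy') = f(yy'z)f(z)^{-1}.$$
Hence $\phi$ is a homomorphism. Finally, $(1-2\xi)\P(f(y) \neq \phi(y)) \leq \xi$.
\end{proof}

\begin{lemma}\label{chief}
Let $\Gamma$ be a subgroup of a direct product of groups of order at most $b$. Then the centraliser of every chief factor of $\Gamma$ has index at most $b$.
\end{lemma}

\begin{proof}
Let $\Gamma^{(i)}$ consist of the elements of $\Gamma$ that are trivial in the first $i$ coordinates. The kernel of the $i^{\operatorname{th}}$ coordinate projection has index at most $b$, and it centralises $\Gamma^{(i-1)}/\Gamma^{(i)}$. Refine this normal series to a chief series, and apply the Jordan--H\"older theorem for groups with operators.
\end{proof}

\end{document}
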